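\documentclass[a4paper,11pt]{article}
\usepackage[margin=22mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\S}{\mathbb S}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\bb}{\mathbf b}
\newcommand{\bN}{\mathbf N}
\newcommand{\bn}{\mathbf n}
\newcommand{\bB}{\mathbf B}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Per}{\operatorname{Per}}

\title{Balanced points and planar ends:\\ Generic solvability of the Dirichlet problem for Willmore surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

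\begin{document}
\maketitle

\begin{abstract}
We prove that the Dirichlet problem for Willmore surfaces in $\R^3$ is solvable for an open and dense subset of all boundary data that bound an immersed surface. The solutions are compact, smooth up to the boundary, free of branch points, and of any prescribed orientable topological type. No smallness, symmetry or energy assumption is made. For a residual set of data there are infinitely many solutions, and their energies are unbounded. Neither statement holds for all data. The proof combines a Morse-theoretic study of the boundary term in Simon's monotonicity formula with an approximation theorem for minimal surfaces with planar ends.
\end{abstract}

\section{Introduction and main results}

Throughout, $\Sigma$ is a compact connected oriented surface with non-empty boundary. For a smooth immersion $f\colon\Sigma\to\R^3$, let $g_f$ be the induced metric, $\mathbf H_f$ the sum of the principal curvatures, and $\mathbf A^0_f$ the traceless second fundamental form. The \emph{Willmore energy} is
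\[
\W(f)=\frac14\int_\Sigma \mathbf H_f^2\dd\mathrm{Vol}_{g_f},
\]
and $f$ is a \emph{Willmore immersion} if it solves the Euler--Lagrange equation
\begin{equation}\label{eq:Willmore}
\Delta_{g_f}\mathbf H_f+|\mathbf A_f^0|^2\mathbf H_f=0.
\end{equation}
This equation is invariant under M\"obius transformations. Hence inversions of minimal surfaces solve it, and Bryant \cite{Br84} showed that they close up smoothly at embedded planar ends.

The basic boundary value problem for \eqref{eq:Willmore} prescribes the position and the outer unit conormal,
\begin{equation}\label{eq:Dirichlet}
f=\gamma\quad\text{and}\quad\partial_{\eta_f}f=\bN\quad\text{on }\partial\Sigma.
\end{equation}
The known existence results for this \emph{Dirichlet problem} are of two kinds. Results of the first kind give classical solutions for restricted data. They assume smallness, as in the work of Nitsche \cite{Ni}, or rotational symmetry \cite{DFGS}, or the existence of a competitor of low energy \cite{Sch}. Results of the second kind allow large data but give generalized solutions. Sch\"atzle's solutions \cite{Sch} may have branch points and may pass through infinity. The disks of Da Lio, Palmurella and Rivi\`ere \cite{DPR}, which also have prescribed area, may be branched, and the minimizers of Novaga and Pozzetta \cite{NP} are varifolds. As for the number of solutions, uniqueness holds for special data \cite{Pa,DA} and can fail for surfaces of revolution \cite{Ei}.

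Recently, Blatt and Schlierf \cite{BS} obtained classical solutions of genus zero as limits of the Willmore flow; we refer to their introduction for further literature. With $\Gamma=\gamma(\partial\Sigma)$, their criterion involves the boundary term of Simon's monotonicity formula,
\begin{equation}\label{eq:B}
\bB(x)=\int_\Gamma\frac{\langle\bN(p),p-x\rangle}{|p-x|^2}\dd s(p).
\end{equation}
It requires an immersion $f_0$ satisfying \eqref{eq:Dirichlet} with
\[
\W(f_0)\le\min\Big\{4\pi,\ 8\pi-2\sup_{\R^3}\bB,\ 4\pi-2\sup_\Gamma\bB\Big\}.
\]

In this article we show that, for generic data, classical solutions exist without any such hypothesis and in every genus. The function $\bB$ again plays the central role, but through its critical points rather than its supremum.

\subsection{The Dirichlet problem: main results}

A \emph{datum} is a pair $\bb=(\gamma,\bN)$ of a smooth embedding $\gamma\colon\partial\Sigma\to\R^3$ and a smooth unit vector field $\bN$ normal to $\gamma$. An immersion \emph{spans} $\bb$ if it satisfies \eqref{eq:Dirichlet}. We call $\bb$ \emph{admissible} if some immersion of $\Sigma$ spans it, and we write $\mathcal B$ for the set of admissible data with the $C^\infty$-topology.

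Admissibility is a parity condition. Let $\Gamma_1,\dots,\Gamma_k$ be the components of $\Gamma$, and let $\Gamma_l'$ be a small push-off of $\Gamma_l$ in the direction $\bN$. The linking numbers $L_{lm}=\operatorname{lk}(\Gamma_l',\Gamma_m)$ form a symmetric matrix, and by Lemma~\ref{lem:parity},
\begin{equation}\label{eq:parity}
\bb\in\mathcal B\quad\Longleftrightarrow\quad L_{11}+\dots+L_{kk}\ \text{is even}.
\end{equation}
In particular, $\Gamma$ may be any knot or link.

\begin{theorem}\label{thm:main}
For every $E\ge0$ there is an open and dense set $\mathcal O_E\subset\mathcal B$ such that each datum in $\mathcal O_E$ is spanned by a Willmore immersion $f\in C^\infty(\Sigma,\R^3)$ with $\W(f)>E$.
\end{theorem}

Thus the Dirichlet problem has a classical solution for an open and dense set of admissible data. Letting $E$ vary, we obtain much more.

\begin{corollary}\label{cor:infinite}
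For a residual set of data in $\mathcal B$, the problem \eqref{eq:Willmore}, \eqref{eq:Dirichlet} has infinitely many geometrically distinct smooth solutions $f_j\colon\Sigma\to\R^3$, and $\W(f_j)\to\infty$.
\end{corollary}
\begin{proof}
By \eqref{eq:parity}, $\mathcal B$ is an open subset of a closed subset of a Fr\'echet space, so it is a Baire space. Take the intersection of the sets $\mathcal O_j$, $j\in\mathbb N$.
\end{proof}

\begin{remark}[Genericity cannot be omitted]
Let $\Sigma$ be the unit disk and $\gamma$ the inclusion of the unit circle. By \cite[Theorem~1.1]{DA}, the flat disk is the only Willmore disk with this boundary whose tangent plane is horizontal along it. So there is exactly one solution for $\bN=\gamma$, and there is none for $\bN=-\gamma$; compare \cite[Proposition~1.4]{BS}. Both data are admissible. By Corollary~\ref{cor:infinite}, both are $C^\infty$-limits of data that bound infinitely many Willmore disks.
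\end{remark}

The solutions that we construct are not minimizers. They have large energy and in general self-intersect. We do not describe the exceptional set of data.

\subsection{Proof strategy: Balanced points and minimal surfaces with planar ends}

We first solve the problem for a dense set of data by inverted minimal surfaces. A minimal immersion $X$ has a \emph{planar end} at a puncture if, in a conformal coordinate $w$ centered there,
\begin{equation}\label{eq:planar}
X=\operatorname{Re}(A/w)+h(w),\qquad A\in\C^3\setminus\{0\},\quad \langle A,A\rangle=0,
\end{equation}
with $h$ harmonic near $w=0$. Here and below, $\langle\cdot,\cdot\rangle$ is extended complex bilinearly. Planar ends carry no flux. So the datum of a minimal surface with planar ends has vanishing \emph{flux} $\int_\Gamma\bN\dd s$.

This obstruction is not M\"obius invariant, and we are free to choose the center of inversion. Write $\S^3=\R^3\cup\{\infty\}$. We call $x\in\S^3\setminus\Gamma$ \emph{balanced} if the flux vanishes after one, and hence every, M\"obius transformation that sends $x$ to $\infty$. The balanced points turn out to be the critical points of $\bB$.

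Let $T$ be the unit tangent of $\gamma$ and $\bn=T\times\bN$. We call a datum \emph{asymmetric} if no nonzero conformal Killing field $Z$ of $\R^3$ satisfies $\langle Z,\bn\rangle\equiv0$ on a component of $\Gamma$. This property is M\"obius invariant. It implies that $\bn$ is non-constant on each component.

\begin{theorem}[Balanced points]\label{thm:balanced}
The asymmetric data that have a balanced point are dense in $\mathcal B$.
\end{theorem}

The function $\bB$ is discontinuous at $\Gamma$, and its extrema need not be attained. We extend it to the real blow-up of $\S^3$ along $\Gamma$ and use Morse theory on this manifold with boundary. If there were no critical point, the sum in \eqref{eq:parity} would be odd. Hence the condition needed for a competitor to exist also produces a center of inversion.

The second ingredient shows that, up to approximation, the flux is the only obstruction.

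\begin{theorem}[Approximation with planar ends]\label{thm:approx}
Let $\bb\in\mathcal B$ have vanishing flux, and let $\bn$ be non-constant on each component of $\Gamma$. Fix $m\in\mathbb N$ and a neighborhood $\mathcal U$ of $\bb$. Then there are a connected Riemann surface $\Sigma'$ containing $\Sigma$ in its interior, points $p_1,\dots,p_M\in\Sigma\setminus\partial\Sigma$ with $M\ge m$, and a conformal minimal immersion
\[
X\colon\Sigma'\setminus\{p_1,\dots,p_M\}\to\R^3
\]
with a planar end at each $p_i$, such that the datum of $X|_\Sigma$ lies in $\mathcal U$.
\end{theorem}

Runge-type theorems for minimal surfaces of finite total curvature were proved by Alarc\'on and L\'opez \cite{AL}. The ends they produce have uncontrolled order, and their inversions are in general branched. Our new step is to split such an end into planar ones. For this we use the action of the complex conformal group on null curves, which goes back to Bryant \cite{Br88}. The reverse process, in which planar ends merge, appears in Marque's example of bubbling \cite{Ma}. We work in the spinor representation \cite{KS} and control periods by the method of Alarc\'on and Forstneri\v c \cite{AF}.

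Finally, a small displacement of the boundary along the surface makes the linearized Dirichlet problem invertible. The argument is that of Smale's Morse index theorem \cite{Sm}. The implicit function theorem then turns a dense set of data into an open and dense one.

\subsection{Structure of the article}

Section~\ref{sec:B} contains the analysis of $\bB$ and the proof of Theorem~\ref{thm:balanced}. In Section~\ref{sec:approx} we prove Theorem~\ref{thm:approx}. Nondegeneracy and the proof of Theorem~\ref{thm:main} follow in Section~\ref{sec:main}. The criterion \eqref{eq:parity} is verified in Appendix~\ref{app:parity}.

\section{Critical points of the boundary functional}\label{sec:B}

We regard $\bN$, $T$, $\bn$ and the curvature vector $\kappa$ as vector fields along $\Gamma$. A prime denotes the derivative with respect to arclength.

\subsection{Extension to the blow-up}

\begin{lemma}\label{lem:critical}
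The function $\bB$ extends smoothly to $\S^3\setminus\Gamma$, and its critical points are the balanced points.
\end{lemma}
\begin{proof}
For $x=y/|y|^2$, the integrand in \eqref{eq:B} equals
\[
\frac{\langle\bN,|y|^2p-y\rangle}{1-2\langle p,y\rangle+|p|^2|y|^2}.
\]
This is smooth near $y=0$, where its gradient is $-\bN$. This settles the point $\infty$. For $x\in\R^3\setminus\Gamma$, the inversion centered at $x$ reflects $\bN$ and multiplies $\mathrm ds$ by $|p-x|^{-2}$. The flux of the inverted datum is therefore
\[
\int_\Gamma\Big(\frac{\bN}{|p-x|^2}-2\frac{\langle\bN,p-x\rangle(p-x)}{|p-x|^4}\Big)\dd s=-\nabla\bB(x).\qedhere
\]
\end{proof}

Near $\Gamma$ we use the coordinates $(q,r,\vartheta)$ given by
\[
x=q+rv,\qquad q\in\Gamma,\quad r>0,\quad v=\cos\vartheta\,\bN(q)+\sin\vartheta\,\bn(q).
\]
Adding the tori $\{r=0\}$ to $\S^3\setminus\Gamma$ gives a compact connected manifold $\M$ with $\partial\M=\Gamma\times\S^1$. The boundary values in the next lemma are those of \cite[Lemma~C.3]{BS}. We also need the normal derivatives.

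\begin{lemma}\label{lem:extension}
The function $\bB$ extends smoothly to $\M$. There are smooth functions $c,\beta$ on $\Gamma$ such that
\begin{equation}\label{eq:boundary}
\bB(q,0,\vartheta)=c(q)-\pi\cos\vartheta,\qquad
\partial_r\bB(q,0,0)=\beta(q),\qquad \partial_r\bB(q,0,\pi)=-\beta(q).
\end{equation}
If $\bN$ depends smoothly on finitely many parameters, then so do $c$ and $\beta$.
\end{lemma}
\begin{proof}
Parametrize $\Gamma$ by arclength as $p=p(s)$ with $p(0)=q$. Then $|p-x|^2=r^2+s^2h(s,x)$, where $h$ is smooth and $h(0,x)=1-r\langle\kappa,v\rangle$. So $w=s\sqrt h$ is a smooth change of variable for small $s$ and $r$. Let $\chi$ be an even cutoff function with small support that equals one near $0$. Up to a function of $x$ that is smooth across $\Gamma$, the function $\bB$ equals
\[
\int_\R\frac{\chi(w)\,g(w,x)}{w^2+r^2}\dd w,\qquad\text{where}\quad g(w,x)=\langle\bN(p),p-x\rangle\frac{\mathrm ds}{\mathrm dw}.
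\]
Only the even part of $g$ in $w$ contributes. By Whitney's theorem on even functions \cite{Wh}, this part is $G(w^2,x)$ for a smooth function $G$, which we extend smoothly to negative first arguments. Since $r^2$ is smooth in $x$, both
\[
\frac{G(w^2,x)-G(-r^2,x)}{w^2+r^2}\qquad\text{and}\qquad\int_\R\frac{\chi(w)}{w^2+r^2}\dd w-\frac\pi r=\int_\R\frac{\chi(w)-1}{w^2+r^2}\dd w
\]
are smooth across $\Gamma$. Hence
\[
\bB(x)=A(x)+\frac{\pi}{r}\,G(-r^2,x)
\]
with $A$ smooth across $\Gamma$. The function $G(-r^2,x)$ is smooth in $x$ and vanishes on $\Gamma$. So $\bB$ is smooth in $(q,r,\vartheta)$ up to $r=0$.

We have $g(0,x)=-r\cos\vartheta\,(1-r\langle\kappa,v\rangle)^{-1/2}$. From $\langle\bN',T\rangle=-\langle\bN,\kappa\rangle$ we get
\[
\langle\bN(p),p-q\rangle=-\tfrac12\langle\kappa,\bN\rangle s^2+O(s^3),
\]
so $\partial_w^2g(0,q)=-\langle\kappa,\bN\rangle$. Using $G(-r^2,x)=g(0,x)-\frac12r^2\partial_w^2g(0,q)+O(r^3)$, we find
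\[
\bB=A(q+rv)-\pi\cos\vartheta+\frac{\pi r}2\big(\langle\kappa,\bN\rangle-\cos\vartheta\,\langle\kappa,v\rangle\big)+O(r^2).
\]
The bracket vanishes for $\vartheta=0$ and for $\vartheta=\pi$. This gives \eqref{eq:boundary} with $c=A|_\Gamma$ and $\beta=\langle\nabla A,\bN\rangle$. Every step can be carried out with parameters.
\end{proof}

\subsection{Morse theory and the parity condition}

We use Morse theory on manifolds with boundary in the following form, see \cite{Bra,La}. Let $B$ be a smooth function without critical points on a compact manifold $\M$. Suppose that $B|_{\partial\M}$ is a Morse function whose critical points have distinct values. Call a critical point of $B|_{\partial\M}$ \emph{active} if the inward derivative of $B$ is positive there. Then the homotopy type of $\M^t=\{B\le t\}$ changes only at the levels of active points. At an active point of index $j$, a $j$-cell is attached, namely the descending disk of $B|_{\partial\M}$.

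\begin{proposition}\label{prop:Morse}
Let $\bb\in\mathcal B$, and suppose that $c'$ and $\beta$ have no common zero. Then $\bb$ has a balanced point.
\end{proposition}
\begin{proof}
Suppose not. By Lemma~\ref{lem:critical}, $\bB$ has no critical point in the interior of $\M$. By \eqref{eq:boundary} and the hypothesis, its differential does not vanish on $\partial\M$ either. Adding a small smooth function on $\S^3$ to $\bB$ preserves these properties and the form of \eqref{eq:boundary}. We may thus assume that $c$ is a Morse function and that the numbers $c(q)\pm\pi$, for the critical points $q$ of $c$, are pairwise distinct. All homology groups below have coefficients in $\Z_2$.

\emph{Step 1: The cells.} The critical points of $\bB|_{\partial\M}$ are the points $(q,0)$ and $(q,\pi)$ with $c'(q)=0$. By \eqref{eq:boundary}, exactly one of the two is active for each such $q$:
\[
\begin{array}{c|c|c|c|c}
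&\text{active point}&\text{level}&\text{index if $q$ is a minimum}&\text{index if $q$ is a maximum}\\\hline
\beta(q)>0&(q,0)&c(q)-\pi&0&1\\
\beta(q)<0&(q,\pi)&c(q)+\pi&1&2
\end{array}
\]
We call the cells of the first row \emph{lower} and those of the second row \emph{upper}. Let $a_0,a_1$ count the lower cells and $b_1,b_2$ the upper cells, according to dimension. The function $c$ has as many local minima as local maxima, so $a_0+b_1=a_1+b_2$. Moreover, $a_0-a_1-b_1+b_2=\chi(\M)=0$. It follows that
\begin{equation}\label{eq:count}
a_0=a_1.
\end{equation}

\emph{Step 2: Exactly one lower cell creates a cycle.} A $1$-cell either joins two components of the sublevel set or creates a $1$-cycle. Suppose that a circle in $\partial\M$ passes through the active point of a $1$-cell, and that the restriction of $\bB$ to the circle has its unique maximum there, which is nondegenerate. Then the circle runs over the cell exactly once. So the cell creates a cycle, and the circle is nonzero in homology just above this level.

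For an upper $1$-cell at $(q,\pi)$, the meridian $\{q\}\times\S^1$ is such a circle. Hence only lower $1$-cells join components. Since $\M$ is connected, exactly $a_0-1$ of them do so. By \eqref{eq:count}, exactly one lower $1$-cell creates a cycle.

Let $q_-\in\Gamma_i$ and $q_+\in\Gamma_j$ be the global minimum and maximum points of $c$. The minimum and maximum of $\bB$ on $\M$ are attained on the boundary, hence at $(q_-,0)$ and $(q_+,\pi)$. By \eqref{eq:boundary}, this forces $\beta(q_-)>0$ and $\beta(q_+)>0$. Let $\lambda_l=\Gamma_l\times\{0\}$ be the longitudes. On $\lambda_j$, the function $\bB$ has its unique maximum at the active point $(q_+,0)$. So the cell at $(q_+,0)$ is the one lower cell that creates a cycle.

\emph{Step 3: The linking matrix.} Let $t$ be slightly larger than $c(q_-)+\pi$. Since $(q_-,\pi)$ is not active, $\M^t$ is built from lower cells only, and these have dimension at most one. By Step~2, $H_1(\M^t)$ has dimension one if $c(q_+)-\pi<t$ and is zero otherwise.

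The meridians $\mu_1,\dots,\mu_k$ of the components of $\Gamma$ form a basis of $H_1(\M)$, and $\mu_i=\{q_-\}\times\S^1$ lies in $\M^t$. Therefore
\[
H_1(\M^t)=\{0,\mu_i\}\qquad\text{and}\qquad c(q_+)-\pi<t.
\]
The inequality shows that every longitude lies in $\M^t$. The class of $\lambda_j$ is nonzero when it first appears, and it remains nonzero in $\M^t$ because no $2$-cell is attached below $t$. Thus, in $H_1(\M)$,
\[
\lambda_j=\mu_i\qquad\text{and}\qquad\lambda_l\in\{0,\mu_i\}\quad\text{for all }l.
\]
On the other hand, $\lambda_l=\sum_mL_{lm}\mu_m$. So, modulo two, all columns of $L$ other than the $i$-th vanish, and $L_{ji}=1$. Since $L$ is symmetric, $j=i$. Hence $L_{11}+\dots+L_{kk}$ is odd, contradicting \eqref{eq:parity}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
We first show that asymmetric data are open and dense. For a component $\Gamma_l$, let $V$ be the space of conformal Killing fields $Z$ with $\langle Z,\bn\rangle\equiv0$ on $\Gamma_l$. As $V$ is a subspace of a ten-dimensional space, it is already determined by this condition at finitely many points. In particular, $V=0$ is an open condition. Suppose that $0\ne Z\in V$. A small modification of the datum near one further point can move the pair $(\gamma,\bn)$ at that point to any nearby element of $\R^3\times\S^2$. So we can make $\langle Z,\bn\rangle$ nonzero there, which lowers $\dim V$. After finitely many steps the datum is asymmetric.

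Now let $\bb\in\mathcal B$ be asymmetric. For a smooth function $\varphi$ on $\Gamma$, replace $\bN$ by $\cos\varphi\,\bN+\sin\varphi\,\bn$, and let $J_\varphi=(c',\beta)\colon\Gamma\to\R^2$ be the corresponding map. Fix $q\in\Gamma$ and suppose that $\varphi$ vanishes near $q$. Then the change of $\bB$ is smooth near $q$, and $J_\varphi(q)-J_0(q)$ consists of its derivatives at $q$ in the directions $T(q)$ and $\bN(q)$. To first order in $\varphi$, its derivative in a direction $e$ is
\[
\int_\Gamma\varphi(p)\,\frac{\langle\bn(p),Z_e(p)\rangle}{|p-q|^4}\dd s(p),\qquad Z_e(p)=2\langle e,p-q\rangle(p-q)-|p-q|^2e.
\]
For $e\ne0$, the field $Z_e$ is a nonzero conformal Killing field. By asymmetry, the integral is nonzero for some such $\varphi$. So the linearization of $\varphi\mapsto J_\varphi(q)$ at $\varphi=0$ is onto $\R^2$.

By compactness of $\Gamma$ and Lemma~\ref{lem:extension}, there is a finite-dimensional space $Y$ of functions such that $(\varphi,q)\mapsto J_\varphi(q)$ is a submersion near $\{0\}\times\Gamma\subset Y\times\Gamma$. There, its zero set is a manifold of dimension $\dim Y-1$, whose projection to $Y$ has measure zero. Hence $J_\varphi$ has no zero for almost every small $\varphi\in Y$. These data are asymmetric and admissible, and Proposition~\ref{prop:Morse} applies to them.
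\end{proof}

\section{Approximation by minimal surfaces with planar ends}\label{sec:approx}

Throughout this section, $\bb$ is as in Theorem~\ref{thm:approx}, and $f_0$ is an immersion spanning it.

\subsection{Spinors and periods}

Give $\Sigma$ the complex structure induced by $f_0$. By passing to the double and restricting to a collar, we regard $\Sigma$ as a domain with real-analytic boundary in an open Riemann surface $R$ that deformation retracts onto $\Sigma$. The map
\[
\Phi(s)=\big(s_1^2-s_2^2,\ i(s_1^2+s_2^2),\ 2s_1s_2\big)
\]
is a double covering of $\{\xi\in\C^3\setminus\{0\}:\langle\xi,\xi\rangle=0\}$ by $\C^2\setminus\{0\}$.

Let $\theta$ be a nowhere vanishing holomorphic $1$-form on $R$. Since $f_0$ is conformal, $2\partial f_0/\theta$ takes values in this punctured cone. The obstruction to lifting it lies in $H^1(\Sigma;\Z_2)$. Every class in $H^1(R;\Z)$ is represented by a nowhere vanishing holomorphic function, so we can remove the obstruction by multiplying $\theta$ with such a function. Thus
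\begin{equation}\label{eq:sigma}
2\partial f_0=\Phi(\sigma)\theta\qquad\text{with}\quad\sigma\in C^\infty(\Sigma,\C^2\setminus\{0\}).
\end{equation}
The ratio $[\sigma_1:\sigma_2]$ determines the unit normal of $f_0$. We have $\operatorname{Re}(2\partial f_0)=\mathrm df_0$, and by the assumption on the flux,
\begin{equation}\label{eq:flux}
\int_{\partial\Sigma}\Phi(\sigma)\theta=i\int_\Gamma\bN\dd s=0.
\end{equation}

Choose disjoint smooth arcs in $\Sigma$, with endpoints on $\partial\Sigma$ and transverse to it, that cut $\Sigma$ into a disk. Together with $\partial\Sigma$ they form a connected graph $K$. If $\Sigma$ is a disk, then $K=\partial\Sigma$ is a single closed edge. Each boundary circle contains an interval on which $\bn'\ne0$. We place all endpoints in these intervals and bend the arcs near their endpoints, so that the normal of $f_0$ is non-constant on every edge. Then
\begin{equation}\label{eq:span}
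\text{on every edge of $K$, the map $\sigma$ has no zero and its values span $\C^2$.}
\end{equation}
Fix $p_0\in\Sigma\setminus K$ and a holomorphic function $z$ on $R$ whose only zero is a simple zero at $p_0$. Let $\Sigma'\subset R$ be the union of $\Sigma$ and a compact collar.

We use the Runge--Mergelyan theorem on open Riemann surfaces, see \cite[Section~1.12]{AFL}. Let $S\subset R$ be a finite union of smooth arcs and smoothly bounded compact domains. Let $P\subset R\setminus S$ be a finite set that meets every relatively compact component of $R\setminus S$. Then every continuous function on $S$ that is holomorphic in the interior is a uniform limit of meromorphic functions on $R$ with poles in $P$.

For a set $\mathcal E$ of edges of $K$ and $u\in C^0(K,\C^2)$, put
\[
\Per_{\mathcal E}(u)=\Big(\int_e\Phi(u)\theta\Big)_{e\in\mathcal E}\in(\C^3)^{\mathcal E}.
\]

\begin{lemma}\label{lem:periods}
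Let $s\in C^0(K,\C^2)$ satisfy \eqref{eq:span}. Then $D\Per_{\mathcal E}(s)$ is onto. Suppose that it maps $u_1,\dots,u_d$ to a basis, and that $s^\nu\to s$ and $u_j^\nu\to u_j$ uniformly on $K$. Then there are $t^\nu\to0$ in $\C^d$ such that, for large $\nu$,
\[
\Per_{\mathcal E}\Big(s^\nu+\sum_jt_j^\nu u_j^\nu\Big)=\Per_{\mathcal E}(s).
\]
\end{lemma}
\begin{proof}
A variation supported in the interior of one edge affects only that edge. Suppose that $a\in\C^3$ annihilates the images of all variations of this kind. Write $\langle a,\Phi(s)\rangle=s^{\mathsf T}Q_as$ with a symmetric matrix $Q_a$. Then $Q_as\equiv0$ on the edge. By \eqref{eq:span}, $Q_a=0$, so $a=0$. This proves surjectivity. The second claim follows from the implicit function theorem.
\end{proof}

\subsection{Splitting a pole into planar ends}

Let $s$ be a $\C^2$-valued meromorphic function. We call a pole $p$ of $s$ \emph{planar} if it is simple and $\Phi(s)\theta$ has no residue at $p$. In this case $\operatorname{Re}\int\Phi(s)\theta$ has the form \eqref{eq:planar} near $p$. Since $\Phi$ is quadratic, we have the following.
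\begin{equation}\label{eq:stay}
\text{A planar pole $p$ stays planar if we add to $s$ a holomorphic function that vanishes at $p$.}
\end{equation}

\begin{lemma}\label{lem:split}
Let $s$ be meromorphic and without zeros on a closed coordinate disk $\Delta=\{|z|\le\delta\}$. Suppose that its only pole is a pole of order $m\ge1$ at $0$, and that $\Phi(s)\theta$ has no residue. Then there are $M\ge2m-1$ and meromorphic functions $s^\nu$ on $\Delta$ with the following properties. Each $s^\nu$ has exactly $M$ poles, all of them planar. As $\nu\to\infty$, the poles tend to $0$, and $s^\nu\to s$ uniformly on compact subsets of $\Delta\setminus\{0\}$.
\end{lemma}
\begin{proof}
The form $\Phi(s)\theta$ has a meromorphic primitive $F\colon\Delta\to\C^3$ with a pole of order $2m-1$. On $\Delta\setminus\{0\}$ we have $\partial_zF\ne0$ and $\langle\partial_zF,\partial_zF\rangle=0$. Let $M$ be the larger of the pole orders of $F$ and $\langle F,F\rangle$. For $a\in\C^3$ with $\langle a,a\rangle\ne0$, put
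\[
\Lambda_a=1+2\langle a,F\rangle+\langle a,a\rangle\langle F,F\rangle\qquad\text{and}\qquad F_a=\frac{F+\langle F,F\rangle a}{\Lambda_a}.
\]
As $a\to0$, we have $F_a\to F$ locally uniformly on $\Delta\setminus\{0\}$, and $z^M\Lambda_a\to z^M$ uniformly on $\Delta$.

Let $a^*=a/\langle a,a\rangle$ and $Y=F+a^*$, and let $\rho_a(y)=y-2\langle y,a\rangle a^*$ be the reflection along $a$. A direct computation gives
\[
\Lambda_a=\langle a,a\rangle\langle Y,Y\rangle\qquad\text{and}\qquad F_a=a^*+\frac1{\langle a,a\rangle}\,\rho_a\Big(\frac Y{\langle Y,Y\rangle}\Big).
\]
The differential of $y\mapsto y/\langle y,y\rangle$ is a nonzero multiple of a reflection. So $\partial_zF_a$ is a nonzero null vector at every point of $\Delta\setminus\{0\}$ where $\Lambda_a\ne0$.

Almost every $a$ has the following two properties:
\begin{itemize}
\item[(i)] $z^M\langle Y,Y\rangle$ does not vanish at $0$;
\item[(ii)] $-a^*$ does not lie on the surface $\{F(z)+\tau\,\partial_zF(z):z\in\Delta\setminus\{0\},\ \tau\in\C\}$.
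\end{itemize}
Indeed, the value in (i) is an affine function of $a^*$ that is not identically zero, and the surface in (ii) has measure zero in $\C^3$.

Take a sequence $a\to0$ with these properties. By (i), $F_a$ is holomorphic at $0$. By Hurwitz's theorem, $\Lambda_a$ has $M$ zeros $p_1,\dots,p_M$ in $\Delta\setminus\{0\}$, and they tend to $0$. At a multiple zero we would have $\langle Y,Y\rangle=\langle Y,\partial_zF\rangle=0$. Two orthogonal null vectors in $\C^3$ are linearly dependent, so this contradicts (ii). Also $Y\ne0$ by (ii). Hence $F_a$ has exactly $M$ poles, and they are simple.

Put $P_a=\prod_i(z-p_i)$. The holomorphic map $P_a^2\,\mathrm dF_a/\theta$ sends $\Delta\setminus\{0\}$ to the punctured null cone. It converges locally uniformly there to $\Phi(z^Ms)$. So its monodromy with respect to $\Phi$ around $0$ is eventually trivial, and it has a lift $\tilde s_a$ that converges to $z^Ms$. The lift is bounded near $0$, hence holomorphic on $\Delta$. The function $s_a=\tilde s_a/P_a$ has simple poles at the $p_i$ and satisfies $\Phi(s_a)\theta=\mathrm dF_a$. This form has no residues, so the poles are planar.
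\end{proof}

\subsection{Proof of the approximation theorem}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
We say that functions \emph{converge along $K$} if they converge uniformly on $K$ and in $C^\infty(\partial\Sigma)$. Let $\mathcal E$ be the set of all edges.

\emph{Step 1: Approximation with one pole.} There are meromorphic functions $\sigma^\nu$ on $R$, with poles only at $p_0$, that converge to $\sigma$ along $K$. To see this, approximate $\sigma$ on each boundary circle by partial sums of its Fourier series in an annular holomorphic coordinate. These sums are holomorphic on thin closed annuli around $\partial\Sigma$. Extend them continuously over the arcs so that they stay uniformly close to $\sigma$. Then apply the Runge--Mergelyan theorem on the union of $K$ and the annuli, and use the Cauchy estimates.

By Lemma~\ref{lem:periods} and the same theorem, there are meromorphic functions $u_1,\dots,u_d$, with poles only at $p_0$, that $D\Per_{\mathcal E}(\sigma)$ maps to a basis. After adding to $\sigma^\nu$ a tiny multiple of a large power of $1/z$, we may assume that its pole order exceeds $m$ and the pole orders of all $u_j$. By Lemma~\ref{lem:periods}, there are $t^\nu\to0$ such that $s=\sigma^\nu+\sum_jt_j^\nu u_j$ satisfies
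\begin{equation}\label{eq:Per}
\Per_{\mathcal E}(s)=\Per_{\mathcal E}(\sigma).
\end{equation}
Fix $\nu$ large. Then $s$ is as close to $\sigma$ along $K$ as we wish, satisfies \eqref{eq:span}, and has a pole of order at least $m$ at $p_0$. By \eqref{eq:flux}, \eqref{eq:Per} and the residue theorem, $\Phi(s)\theta$ has no residue at $p_0$.

\emph{Step 2: Splitting the pole.} Choose $\delta>0$ so small that $\Delta=\Sigma'\cap\{|z|\le\delta\}$ is a coordinate disk around $p_0$ that is disjoint from $K$ and contains no zero of $s$. Let $s^\nu$ and $M\ge m$ be given by Lemma~\ref{lem:split}. Let $P_\nu$ be the monic polynomial in $z$ of degree $M$ whose zeros are the poles of $s^\nu$, so that $P_\nu\to z^M$.

On the annulus $\{\delta/2\le|z|\le\delta\}$, take the Laurent decomposition
\[
\frac{s^\nu-s}{P_\nu}=u_+^\nu(z)+u_-^\nu(z).
\]
Here $u_+^\nu$ is holomorphic for $|z|\le\delta$, and $u_-^\nu$ is holomorphic for $|z|\ge\delta/2$ and vanishes at infinity. The left-hand side tends to zero, so $u_-^\nu\to0$ uniformly for $|z|\ge\delta$. Define
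\[
\hat s^\nu=\begin{cases}s^\nu-P_\nu u_+^\nu(z)&\text{on }\Delta,\\ s+P_\nu u_-^\nu(z)&\text{on }\Sigma'\cap\{|z|\ge\delta/2\}.\end{cases}
\]
The two expressions agree on the annulus. By \eqref{eq:stay}, $\hat s^\nu$ is meromorphic on $\Sigma'$ with exactly $M$ poles, all planar. Moreover, $\hat s^\nu\to s$ uniformly on a neighborhood of $K$.

\emph{Step 3: Removing zeros.} The image of $-\hat s^\nu/P_\nu$ has measure zero in $\C^2$. Choose $v_\nu\to0$ outside this image, and replace $\hat s^\nu$ by $\hat s^\nu+P_\nu v_\nu$. The properties from Step~2 persist, and now $\hat s^\nu$ has no zero in $\Sigma'$.

\emph{Step 4: Restoring the periods.} Remove one boundary edge from $\mathcal E$ to obtain $\mathcal E'$, and let $K'$ be the union of the edges in $\mathcal E'$. Then $R\setminus K'$ has no relatively compact component. As $z$ and $s$ do not vanish on $K'$, every continuous $\C^2$-valued function on $K'$ has the form $z^{2M}hs$ with a continuous matrix-valued function $h$. By Lemma~\ref{lem:periods} and the Runge--Mergelyan theorem, there are holomorphic matrix-valued functions $h_j$ on $R$ such that $D\Per_{\mathcal E'}(s)$ maps the functions $z^{2M}h_js$ to a basis.

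Since $P_\nu^2h_j\hat s^\nu\to z^{2M}h_js$ on $K$, Lemma~\ref{lem:periods} gives $t^\nu\to0$ such that
\[
\bar s^\nu=\Big(\operatorname{Id}+P_\nu^2\sum_jt_j^\nu h_j\Big)\hat s^\nu\qquad\text{satisfies}\qquad\Per_{\mathcal E'}(\bar s^\nu)=\Per_{\mathcal E'}(\sigma).
\]
For large $\nu$ the matrix is invertible on $\Sigma'$, so $\bar s^\nu$ has no zeros. Its poles are planar by \eqref{eq:stay}. By the residue theorem and \eqref{eq:flux}, the integral over the remaining edge also agrees with that for $\sigma$. Finally, $\bar s^\nu\to s$ along $K$.

\emph{Step 5: Conclusion.} The cycles in $K$ generate $H_1(\Sigma')$. By \eqref{eq:sigma}, the real part of $\Phi(\bar s^\nu)\theta$ has no periods over them, and it has none around the poles. Hence
\[
X=\operatorname{Re}\int\Phi(\bar s^\nu)\theta
\]
is a well-defined conformal minimal immersion with $M$ planar ends. Normalize it to agree with $f_0$ at one point of $K$. Since $K$ is connected and $\bar s^\nu$ is close to $\sigma$ along $K$, both $X$ and $\mathrm dX$ are $C^\infty$-close on $\partial\Sigma$ to $f_0$ and $\mathrm df_0$. So the datum of $X|_\Sigma$ lies in $\mathcal U$ if the approximations in Steps~1 and~4 are close enough.
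\end{proof}

\section{Nondegeneracy and proof of the main result}\label{sec:main}

Let $f$ be a Willmore immersion with unit normal $\bn_f$. Let $\mathcal L_fu$ be the linearization of the left-hand side of \eqref{eq:Willmore} in the direction $u\bn_f$. The operator $\mathcal L_f$ has principal part $\Delta_{g_f}^2$. It is formally self-adjoint, since it represents twice the second variation of $\W$. We call $f$ \emph{nondegenerate} if
\[
\mathcal L_fu=0\ \text{ in }\Sigma,\qquad u=\partial_{\eta_f}u=0\ \text{ on }\partial\Sigma
\]
has only the trivial solution.

\begin{lemma}\label{lem:open}
For every $E$, the set of data spanned by a smooth nondegenerate Willmore immersion with energy larger than $E$ is open.
\end{lemma}
\begin{proof}
Let $f$ be such an immersion, spanning $(\gamma,\bN)$. In collar coordinates $(q,\rho)$, with $\rho\ge0$, write $\partial_\rho f=a\,\partial_q\gamma-b\,\bN$ at $\rho=0$, where $b>0$. Let $\chi$ be a cutoff function that equals one near $\rho=0$. For a nearby datum $(\tilde\gamma,\tilde\bN)$, the map
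\[
\tilde f=f+\chi(\rho)\Big(\tilde\gamma-\gamma+\rho\,a\,\partial_q(\tilde\gamma-\gamma)-\rho\,b\,(\tilde\bN-\bN)\Big)
\]
is a smooth immersion that is close to $f$ and spans $(\tilde\gamma,\tilde\bN)$. The same is true, in $C^{4,\alpha}$, of $\tilde f+u\bn_f$ for every small $u$ in
\[
\mathcal X=\{u\in C^{4,\alpha}(\Sigma):u=0\text{ and }\mathrm du=0\text{ on }\partial\Sigma\},\qquad 0<\alpha<1.
\]
The left-hand side of \eqref{eq:Willmore} for $\tilde f+u\bn_f$ is a smooth map from a neighborhood of $(f,0)$ in $C^{4,\alpha}(\Sigma,\R^3)\times\mathcal X$ to $C^{0,\alpha}(\Sigma)$. Its derivative in $u$ at $(f,0)$ is $\mathcal L_f$. By Schauder theory \cite{ADN}, this operator is Fredholm of index zero, and by nondegeneracy it is invertible. The implicit function theorem gives a solution $u$ for every $\tilde f$ near $f$, and elliptic regularity shows that $u\in C^\infty(\Sigma)$. Nondegeneracy and the inequality $\W>E$ are open conditions in $C^{4,\alpha}$.
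\end{proof}

\begin{lemma}\label{lem:nondeg}
Let $f$ be a real-analytic Willmore immersion of a neighborhood of $\Sigma$. Let $\Sigma_t$, $0\le t\le\delta$, be obtained by adding a collar of width $t$ to $\Sigma$ within this neighborhood. Then $f|_{\Sigma_t}$ is nondegenerate for all but finitely many $t$.
\end{lemma}
\begin{proof}
Let $Q$ be the symmetric bilinear form of $\mathcal L_f$ on $W_0^{2,2}(\Sigma_\delta)$. Suppose that $f|_{\Sigma_t}$ is degenerate for $t_1<\dots<t_d$. Let $u_1,\dots,u_d$ be corresponding nontrivial solutions, extended by zero. For $i\le j$ we have $u_i\in W_0^{2,2}(\Sigma_{t_j})$, so $Q(u_i,u_j)=0$. Each $u_j$ is real-analytic in the interior of $\Sigma_{t_j}$. It therefore does not vanish identically outside $\Sigma_{t_{j-1}}$, and the $u_j$ are linearly independent. Thus $Q$ vanishes on a $d$-dimensional subspace. By G\aa rding's inequality and Rellich's theorem, $Q$ is positive definite on a subspace of finite codimension. This bounds $d$.
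\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal O_E$ be the set in Lemma~\ref{lem:open}. It remains to show that $\mathcal O_E$ meets every non-empty open set $\mathcal U\subset\mathcal B$.

By Theorem~\ref{thm:balanced}, there is an asymmetric $\bb\in\mathcal U$ with a balanced point $x_0$. After applying a M\"obius transformation close to the identity, we may assume that $x_0\ne\infty$. Choose coordinates with $x_0=0$, and let $I(x)=x/|x|^2$. Shrinking $\mathcal U$ around $\bb$, we may assume that there is a constant $C$ such that all data in $\mathcal U$ satisfy $0\notin\Gamma$ and $|\bB(0)|\le C$. Fix $m$ with $4\pi m>E+2C$.

The inverted datum $I\bb$ has vanishing flux and is asymmetric. By \eqref{eq:parity}, it is admissible. Theorem~\ref{thm:approx} gives a minimal immersion $X$ with $M\ge m$ planar ends whose datum is as close to $I\bb$ as we wish. After a small translation, $X$ omits the origin. So
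\[
f=I\circ X
\]
takes values in $\R^3$, and we may assume that its datum lies in $\mathcal U$.

Near an end, \eqref{eq:planar} gives
\[
f=\frac{|w|^2X}{|w|^2|X|^2}=\frac{\operatorname{Re}(A\bar w)+|w|^2h}{\frac12|A|^2+2\operatorname{Re}\big(\bar w\langle A,h\rangle\big)+|w|^2|h|^2}.
\]
Hence $f$ extends over the punctures to a real-analytic immersion of $\Sigma'$, which sends each puncture to $0$. By M\"obius invariance and continuity, it solves \eqref{eq:Willmore} everywhere.

For an immersion of a compact surface and a point $x\notin\Gamma$, Simon's monotonicity formula \cite{Si}, in the version with boundary \cite[Proposition~C.1]{BS}, implies
\[
\W(f)+2\bB(x)\ge4\pi\,\#f^{-1}(x).
\]
Taking $x=0$, we obtain $\W(f|_\Sigma)\ge4\pi M-2C>E$.

By Lemma~\ref{lem:nondeg}, there are arbitrarily small $t>0$ for which $f|_{\Sigma_t}$ is nondegenerate. Choose diffeomorphisms $\phi_t\colon\Sigma\to\Sigma_t$ that converge smoothly to the identity as $t\to0$. For small such $t$, the map $f\circ\phi_t$ is a nondegenerate Willmore immersion with energy larger than $E$, and its datum lies in $\mathcal U$. Hence $\mathcal O_E\cap\mathcal U\ne\emptyset$.
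\end{proof}

\appendix
\section{The topological obstruction}\label{app:parity}

The following criterion is classical. We include a proof because Proposition~\ref{prop:Morse} depends on its exact form.

\begin{lemma}\label{lem:parity}
A datum is admissible if and only if $L_{11}+\dots+L_{kk}$ is even.
\end{lemma}
\begin{proof}
Let $f$ span the datum. It embeds a thin collar of $\partial\Sigma$. After a perturbation away from the boundary, we may assume that $f$ is self-transverse and that its restriction to the interior is transverse to $\Gamma$. The unordered pairs $\{x,y\}$ with $x\ne y$ and $f(x)=f(y)$ then form a compact one-dimensional manifold. Its boundary consists of the pairs in which exactly one point lies on $\partial\Sigma$. Thus an even number of interior points is mapped to $\Gamma$. A small push-off $\Gamma'$ along $\bN$ misses the collar, so the same number of points is mapped to $\Gamma'$. Therefore $\operatorname{lk}(\Gamma',\Gamma)=\sum_{l,m}L_{lm}$ is even. As $L$ is symmetric, its trace is even.

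Conversely, fix a trivialization of $T\Sigma$. A datum determines an immersion of a collar, and hence, up to homotopy, a map $\partial\Sigma\to SO(3)$. By Hirsch's theorem \cite{Hi}, the datum is admissible if and only if this map extends over $\Sigma$. Since $\Sigma$ is connected, this happens if and only if the classes of the boundary circles add up to zero in $\pi_1(SO(3))=\Z_2$. Giving $\bN$ one additional full twist along $\Gamma_1$ changes this sum, and it changes the trace of $L$ by one. So exactly one of the two data is admissible. By the first part, it is the one with even trace.
\end{proof}

\end{document}
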